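\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\KL}{{\rm KL}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\Poi}{{\rm Poi}}
\newcommand{\Bin}{{\rm Bin}}

\title{Truncation costs only a constant factor for Gaussian inference in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a $p$-dimensional Gaussian distribution with unknown mean and covariance, observed only on an arbitrary set that has probability at least $\alpha$ and is available through membership queries.
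A sampler based on random rotations and exchanges of data points is developed to undo the truncation without estimating any Gaussian parameter.
We prove that it produces $n$ points whose joint law is within total variation $\delta$ of an independent untruncated sample, from $O\{n\alpha^{-4}\log^4(e/\alpha)\}$ observations plus a term polynomial in $1/\alpha$ and $\log(1/\delta)$.
The bound does not involve $p$, the running time is polynomial, and order $n\alpha^{-4}$ observations are shown to be necessary.
Hence, for fixed $\alpha$, every sample size guarantee for Gaussian data remains valid under truncation up to a constant factor.
For example, $O(p/\epsilon^2)$ truncated observations suffice to estimate the covariance matrix in relative spectral norm, where earlier guarantees were quadratic in $p$.
\end{abstract}

\section{Introduction}

Data are often recorded only when they satisfy an eligibility rule or lie in the working range of an instrument.
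When the excluded units leave no trace, the sample is called truncated, and methods designed for complete data become biased.
Corrections for truncated normal samples have been studied for over a century \citep{cohen}, mostly for a few variables and simple sets.

On the other hand, the success of high-dimensional inference rests on the fact that many questions need far fewer observations than there are parameters.
A covariance matrix has order $p^2$ entries, but order $p$ observations determine it in spectral norm \citep{vershynin}.
A Gaussian graphical model of bounded degree and edge strength can be selected from order $\log p$ observations \citep{misra}.
It is natural to ask which of these savings survive truncation.

Several methods have been proposed for high-dimensional truncated data.
For an arbitrary set of constant probability with a membership oracle, \citet{dgtz} estimated the mean and covariance to accuracy $\epsilon$, in Mahalanobis and relative Frobenius norm, from $\tilde O(p^2/\epsilon^2)$ observations.
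\citet{bdnp} replaced $p^2$ by the number of nonzero entries of the precision matrix, which is at least $p$.
\citet{ktz}, \citet{lmz} and \citet{liu} treated unknown sets of restricted form.
Smaller sample sizes are known for particular problems, including sparse regression with a truncated response and known noise variance \citep{drz} and mean testing with identity covariance \citep{canonne}.
For Boolean product distributions, \citet{fkt} showed that untruncated samples can be simulated when the set satisfies a fatness condition.

Despite this progress, the general question has remained open for Gaussian data with unknown covariance.
Likelihood methods must integrate a fitted Gaussian over the truncation set.
This integral is controlled only when the fit is accurate in Frobenius norm, which in general takes order $p^2$ observations.
To our knowledge, it was not known whether order $p$ observations suffice in spectral norm, or even for the mean alone.

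In this paper, we show that all the savings survive.
We convert $O(n)$ truncated observations into $n$ points that are jointly close in total variation to an untruncated sample, so that any existing procedure can be applied to them.
The conversion factor is free of the dimension, and we determine it to be $\alpha^{-4}$ up to a power of $\log(e/\alpha)$.
The method has two stages.
The first is a Gibbs sampler that imputes the missing points through random rotations and never forms a parameter value.
The second passes each new observation through many blocks of points in turn, which removes the remaining error at a cost linear in $n$.

Section \ref{sec:model} introduces the model and the two moves on which the method is built, and Section \ref{sec:comp} gives the algorithms.
Upper and lower bounds are stated in Section \ref{sec:theory} and applied in Section \ref{sec:app}.
Section \ref{sec:disc} discusses limitations, and Appendix \ref{sec:proofs} contains the proofs.

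\section{Model Specification}\label{sec:model}

Let $P=N_p(\mu,\Sigma)$, and let $S\subset\bbR^p$ be a Borel set.
We observe
\[
X_1,X_2,\ldots\overset{i.i.d.}{\sim}P_S,\qquad P_S(A)=P(A\cap S)/P(S).
\]
Our goal is to output $n$ points whose joint law is close to the product measure $P^n$.
Throughout, $c$ and $C$ denote positive universal constants that may change between appearances, while numbered constants are fixed.

\subsection{Rotations across observations}

Let $\bbG_k$ be the group of $k\times k$ orthogonal matrices that fix the vector of ones.
To \emph{rotate} points $z_1,\ldots,z_k\in\bbR^p$ is to draw $O$ from the Haar measure on $\bbG_k$ and replace each $z_i$ by $\sum_jO_{ij}z_j$.
This keeps the sample mean and covariance fixed, and so it preserves $P^k$ whatever $\mu$ and $\Sigma$ are.
Such moves are familiar from the particle model of \citet{kac} and from rotation tests \citep{langsrud}.

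\subsection{Data augmentation without parameters}

A \emph{cloud} is a finite multiset of points.
Write $\Poi(\rho)$ for the Poisson process with mean measure $\rho$, and $\Pi_\lambda=\Poi(\lambda P)$.
Under $\Pi_\lambda$, the points in $S$ are independent of the others, and they form a $P_S$-sample of Poisson size with mean $m=\lambda P(S)$.
Therefore, replacing them by a Poisson number of new observations also preserves $\Pi_\lambda$.

Treating the lost points as latent data goes back to \citet{dlr}; see also \citet{rao}.
Those methods impute the latent points from a fitted parameter, whereas we use rotations.
The resulting chain resembles a Kac system coupled to a thermostat \citep{bonetto}, except that only points in $S$ can be refreshed.

\section{Computation}\label{sec:comp}

Both samplers use a lower bound $\alpha\le P(S)$.

\subsection{Gibbs sampler}

Algorithm 1 takes a number $m>0$ and an integer $L$.
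Set $T=\lceil C_1\alpha^{-5}L^3\rceil$ and $\theta=1/(10L)$.
Start from the empty cloud and run $5L$ epochs of the following form.
\begin{itemize}
\item Draw $\tau$ uniformly from $\{0,\ldots,T-1\}$ and perform $\tau$ rounds. In a round, delete the points in $S$, add a Poisson$(m)$ number of new observations, and rotate the cloud.
\item Keep each point independently with probability $1-\theta$, and replace $m$ by $(1-\theta)m$.
\end{itemize}
To \emph{select} $k$ points from the output is to sample them without replacement in random order.
If the cloud has fewer than $k$ points, we take $k$ new observations instead.

\subsection{Exchange cascade}

Algorithm 2 acts on $b$ blocks of $N$ points and has a reserve of untruncated points.
It takes integers $K\ge2$ and $J$.
Set $q=\lceil1/(8\alpha)\rceil$, and perform $J$ passes of the following form.
\begin{itemize}
\item Rotate every block independently.
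\item With probability $\alpha^4/K$, take a new point from the reserve and carry it through blocks $1,\ldots,b$. At each block, exchange the carried point with the first point of the block.
\item Otherwise, carry a new observation through blocks $1,\ldots,b$. If exactly one of the first $q$ points of a block lies in $S$, exchange the carried point with it.
\item Discard the point being carried after block $b$.
\end{itemize}
What one block releases is reused by the next.
The arrangement is analogous to a countercurrent heat exchanger and to the homogenizer of \citet{ziman}.

\subsection{The complete procedure}\label{sec:complete}

Let $n$ and $\delta\in(0,1/2)$ be given.
A \emph{direct run of size $k$} selects $k$ points from Algorithm 1 with $L=\lceil C\log\{ek/(\alpha\delta)\}\rceil$ and $m=8k+C_2\alpha^{-9}L^7$.
The constants $c_1$ and $C_2$ are those of Section \ref{sec:theory}.
\begin{enumerate}
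\item Make a direct run of size $\lceil C\alpha^{-1}\log(e/\delta)\rceil$, and let $\hat a$ be the fraction of its points in $S$. From now on, replace $\alpha$ by $\max(\alpha,\hat a/2)$.
\item Set $K=\lceil164/c_1\rceil$, $N=2K\lceil C_4\alpha^{-10}\rceil$ and $b=\lceil N^2\log(30/\delta)\rceil$. Fill the reserve by a direct run of size $bN/2$.
\item Form $b$ independent blocks, each by selecting $N$ points from Algorithm 1 with $m=16\alpha N$ and $L=\lceil4\log N\rceil$. Apply Algorithm 2 with $J=\lceil40bN/(c_1\alpha^4)\rceil$.
\item If $bN\ge n$, return the first $n$ points. Otherwise, make the $bN$ points the new reserve, double $b$, and go to step 3.
\end{enumerate}
If the reserve runs out, or more than the $M$ observations in \eqref{budget} below are requested, the procedure stops and returns arbitrary points.

\section{Theoretical Properties}\label{sec:theory}

We work under the following conditions.

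\medskip
\noindent{\bf Condition (A1)} (Condition on the population)
The mean $\mu\in\bbR^p$ and the positive definite matrix $\Sigma$ are unknown.

\noindent{\bf Condition (A2)} (Condition on the survival probability)
$P(S)\ge\alpha$ for a known $\alpha\in(0,1]$.

\noindent{\bf Condition (A3)} (Condition on access to the set)
The indicator $1_S(x)$ can be evaluated at any $x\in\bbR^p$.
\medskip

Condition (A1) involves no sparsity, no eigenvalue bound and no relation between $p$ and $n$.
Conditions (A2) and (A3) are those of \citet{dgtz} and \citet{bdnp}, and they place no restriction on the shape of $S$.
Some knowledge of $S$ is indispensable, since \citet{dgtz} showed that consistent estimation is impossible for an arbitrary unknown set.

Our first result shows that the Gibbs sampler converges at a rate free of the dimension.

\begin{theorem}[Convergence of the Gibbs sampler]\label{thm:gibbs}
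There are universal constants $C_1$ and $C_2$ with the following property.
Suppose (A1)--(A3) hold and $\lambda_0=m/P(S)$ satisfies
\begin{equation}\label{range}
C_2\alpha^{-9}L^7\le\lambda_0\le e^L.
\end{equation}
Let $\lambda=(1-\theta)^{5L}\lambda_0\ge\lambda_0/2$.
Then the output of Algorithm 1 is within total variation $2e^{-L}$ of $\Pi_\lambda$, and its density with respect to $\Pi_\lambda$ is at most $e^{\lambda_0}$.
\end{theorem}

Used alone, Algorithm 1 loses a power of $\log(n/\delta)$ per output point.
The next theorem removes this loss.
It shows that cleaning a block takes on average $O(N\alpha^{-4})$ passes, however many blocks there are.

\begin{theorem}[Convergence of the cascade]\label{thm:cascade}
There are universal constants $c_1\le1$ and $C_3$ with the following property.
Suppose (A1)--(A3) hold, $P(S)\le4\alpha$, and $N\ge C_3K^2\alpha^{-6}$ is a multiple of $K$.
Suppose the blocks have joint density $f$ with respect to $P^{bN}$, and the reserve is an unlimited independent sample from $P$.
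Then the output law $\nu$ of Algorithm 2 satisfies
\[
\chi^2(\nu\,\|\,P^{bN})\le\Pr\{\Bin(J,\gamma)<b\}\int f^2\,dP^{bN},\qquad\gamma=c_1\alpha^4/N.
\]
\end{theorem}

Together, the two theorems give our main result.
Running time counts real arithmetic operations and draws of standard random variables.

\begin{theorem}[Untruncation at a linear rate]\label{thm:main}
Suppose (A1)--(A3) hold.
For all $p,n\ge1$ and $\delta\in(0,1/2)$, the procedure of Section \ref{sec:complete} uses at most
\begin{equation}\label{budget}
M=C\alpha^{-4}\log^4(e/\alpha)\,n+C\{\alpha^{-1}\log(e/\delta)\}^{C}
\end{equation}
observations, and the joint law of its output is within total variation $\delta$ of $P^n$.
It makes $M^{O(1)}$ membership queries and runs in time $pM^{O(1)}$.
\end{theorem}

For fixed $\alpha$, the sample size is thus $O(n)$ even when $\delta=\exp(-n^c)$.
The leading term cannot be improved beyond its logarithmic factor.

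\begin{theorem}[Lower bound]\label{thm:lower}
Let $p\ge1$, $\alpha\le1/3$ and $n\ge C$.
Suppose that, whenever (A1)--(A3) hold, a procedure maps $M$ observations to an output within total variation $1/10$ of $P^n$.
Then $M\ge cn\alpha^{-4}$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} also covers random selection.
Suppose a unit $x$ is recorded with a known probability $w(x)$, where $\int w\,dP\ge\alpha$.
As in \citet{albert}, attach to each observation $x$ a standard normal variable $U$ conditioned on $\Phi(U)\le w(x)$, where $\Phi$ is the standard normal distribution function.
The pair has law $P\otimes N(0,1)$ truncated to $\{(x,u):\Phi(u)\le w(x)\}$, a set of probability $\int w\,dP$.
\end{remark}

\section{Covariance Estimation and Graph Selection under Truncation}\label{sec:app}

Suppose an estimator or test succeeds with probability $1-\eta$ on $n$ Gaussian observations.
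By Theorem \ref{thm:main}, it succeeds with probability at least $1-\eta-\delta$ on the output of our procedure.
The two consequences below use $\delta=1/20$, and $C_\alpha$ denotes a constant bounded by a fixed polynomial in $1/\alpha$.

The sample mean and covariance of $Cp/\epsilon^2$ Gaussian observations satisfy the bounds of the next corollary with probability at least $0.95$ \citep[Sections 3.1 and 4.6]{vershynin}.

\begin{corollary}[Mean and covariance estimation]
Suppose (A1)--(A3) hold and $0<\epsilon<1$.
From $C_\alpha p/\epsilon^2$ truncated observations, one can compute in polynomial time $\hat\mu$ and $\hat\Sigma$ such that, with probability at least $0.9$,
\[
\|\Sigma^{-1/2}(\hat\mu-\mu)\|_2\le\epsilon\quad\text{and}\quad(1-\epsilon)\Sigma\preceq\hat\Sigma\preceq(1+\epsilon)\Sigma.
\]
\end{corollary}

The order $p/\epsilon^2$ is optimal even without truncation, and it improves by a factor $p$ on what follows from \citet{dgtz}.

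Next, suppose the graph of $\Omega=\Sigma^{-1}$ has maximum degree at most $d$, and $|\Omega_{jk}|\ge\kappa(\Omega_{jj}\Omega_{kk})^{1/2}$ on every edge.
\citet{misra} showed that a search over neighborhoods recovers this graph with probability at least $0.95$ from $Cd\kappa^{-2}\log p$ centered Gaussian observations.
An unknown mean is removed by taking differences of pairs.

\begin{corollary}[Graph selection]
Under these assumptions and (A1)--(A3), the graph can be recovered with probability at least $0.9$ from $C_\alpha d\kappa^{-2}\log p$ truncated observations.
\end{corollary}

The sample size in \citet{bdnp}, who aim at Frobenius accuracy, is at least linear in $p$.
Any polynomial-time selection method may be used in place of the search, under its own assumptions and with its own sample size.

\section{Discussion}\label{sec:disc}

We have shown that a known truncation of constant probability changes the sample size of Gaussian inference by at most a constant factor.
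A gap of $\log^4(e/\alpha)$ remains between our bounds.
It arises only from preparing the blocks, because the cascade itself uses $O(n\alpha^{-4})$ observations.
We have not optimized the additive term in \eqref{budget}, whose exponent is large, and we make no claim about performance at practical sample sizes.

Both moves have analogues in other exponential families, where a rotation becomes a draw given the sufficient statistic.
Our proof uses Gaussian structure in Lemmas \ref{lem:quad}--\ref{lem:tail}, and such an extension would need replacements for them.

\appendix
\section{Proofs}\label{sec:proofs}

\noindent{\bf Notation.}
Rotations commute with any affine map applied to all points, so in the analysis of the samplers we take $P=N_p(0,I_p)$.
Write $a=P(S)$, and let $\|\cdot\|$ be the $L^2$ norm under the relevant power of $P$.
Let $\calQ$ be the space of polynomials of degree at most two on $\bbR^p$, and let $u^\perp$ be the component of $u\in L^2(P)$ orthogonal to $\calQ$.

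Averaging over $\bbG_k$ is denoted by $R$.
It is the orthogonal projection onto the \emph{invariant} functions, which are in particular symmetric.
A random cloud is invariant if, given its size $k$, its points in random order have a $\bbG_k$-invariant law.
Since $\bbG_j$ embeds in $\bbG_k$ for $j\le k$, marginalizing and thinning preserve invariance.

For a density $f$ with respect to $\Pi_\lambda$, let $\Ent(f)=\int f\log f\,d\Pi_\lambda$.
Let $\bar f$ be the conditional expectation of $f$ under $\Pi_\lambda$ given the points outside $S$.
For $u\le\lambda$, let $f_u(\omega)=\bbE f(\omega+\eta)$ with $\eta\sim\Pi_{\lambda-u}$.
This is the density with respect to $\Pi_u$ after each point is kept with probability $u/\lambda$.
Finally, let $\varphi(t)=t\log t-t+1$, and for a function $r\ge0$ put
\[
\|r\|_1=\int r\,dP,\qquad D(r)=\int\varphi(r)\,dP,\qquad V(r)=\min\{1,\|\sqrt r-1\|^2\}.
\]
We use the elementary bounds $t\le\varphi(t)+2$ and
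\begin{equation}\label{phi}
(\sqrt t-1)^2\le\varphi(t)\le C(1+\log_+t)(\sqrt t-1)^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
When the current intensity is $\lambda=m/a$, a round maps a density $f$ to $R\bar f$, and thinning maps $f$ to $f_{(1-\theta)\lambda}$.
These maps are averages and they preserve invariance.
The empty cloud has density at most $e^{\lambda_0}$, so the density bound follows.

At a cost $e^{-\lambda_0}\le e^{-L}$ in total variation, change the initial law to $\Pi_{\lambda_0}$ with probability $e^{-\lambda_0}$.
Then all densities lie in $[e^{-\lambda_0},e^{\lambda_0}]$, and Lemma \ref{lem:entropy} applies.

In a given epoch, let $H_t$ be the entropy after $t$ rounds.
If $f$ is the density after $t$ rounds, Jensen's inequality gives $0\le\Ent(f)-\Ent(\bar f)\le H_t-H_{t+1}$.
Averaging Lemma \ref{lem:entropy} over $t=0,\ldots,T-1$ and using convexity, the entropy at the end of the epoch is at most
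\[
\frac{C\alpha^{-5}L^3}{T}H_0+\frac{H_0}{4}+e^{-3L}\le\frac{H_0}{2}+e^{-3L}
\]
when $C_1$ is large.
The initial entropy is at most $\lambda_0\le e^L$, so the final entropy is at most $e^L2^{-5L}+2e^{-3L}\le2e^{-2L}$.
Pinsker's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cascade}]
Let $f^{(i)}$ be the current density of the first $i$ blocks.
Put $Z_i=\|f^{(i)}\|^2$, and $Z_i=1$ for $i\le0$.
We claim that one pass gives
\begin{equation}\label{recursion}
Z_i^{\rm new}\le(1-\gamma)Z_i+\gamma Z_{i-1},\qquad1\le i\le b.
\end{equation}
Rotating the blocks increases no $Z_i$, so we may assume that $f^{(i)}$ is invariant in each block.

Consider a pass that carries an observation, with reference measure $P^{iN}\otimes P_S$ for the first $i$ blocks and the carried point.
Each visit to a block is a measure-preserving involution.
Hence, just before block $i$ is visited, the density is $F=f^{(i)}\circ U$, where $U$ is a measure-preserving bijection that does not involve block $i$.
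Let $\mathcal F$ be the $\sigma$-field generated by the first $i$ blocks after that visit.
The pass decreases $Z_i$ by $\|F-\bbE(F\mid\mathcal F)\|^2$.

On the event that position $j$ of block $i$ is exchanged, an $\mathcal F$-measurable function does not depend on the old point at that position.
These $q$ events are disjoint.
By symmetry, the decrease is therefore at least the integral of $\calE_S(F)$ over the variables outside block $i$, where the form $\calE_S$ of Lemma \ref{lem:gap} acts on block $i$.
Since $U$ does not involve block $i$, this integral equals $\int\calE_S(f^{(i)})\,dP^{(i-1)N}$.
The same argument with reference measure $P^{iN}\otimes P$ shows that a pass from the reserve decreases $Z_i$ by at least $\int\calE_P(f^{(i)})\,dP^{(i-1)N}$.

The squared norm is convex and $\alpha^4/K\le1/2$.
By Lemma \ref{lem:gap}, the decrease under the random choice of pass is at least
\[
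\frac12\int\Big\{\calE_S(f^{(i)})+\frac{\alpha^4}{K}\calE_P(f^{(i)})\Big\}dP^{(i-1)N}\ge\gamma\int\Var(f^{(i)})\,dP^{(i-1)N}=\gamma(Z_i-Z_{i-1}),
\]
where the variance is over block $i$.
This proves \eqref{recursion}.
Iterating, the final value of $Z_b$ is at most $\bbE Z_{b-\Bin(J,\gamma)}$, computed from the initial values.
These are at most $\|f\|^2$, and they equal one at indices $i\le0$, which gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first ignore the limit $M$ on the number of observations.

In a direct run of size $k$, we have $m\le\lambda_0\le m/\alpha\le e^L$ if the constant in $L$ is large, so \eqref{range} holds.
The final intensity is at least $\max(4k,8L)$, so a $\Pi_\lambda$ cloud has fewer than $k$ points with probability at most $e^{-L}$.
By Theorem \ref{thm:gibbs}, the run is within $3e^{-L}\le\delta/10$ of $P^k$.
A Chernoff bound now gives $a/2\le\hat a\le2a$ in step 1, except with probability $\delta/5$.
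On this event, the new value of $\alpha$ satisfies $\alpha\le a\le4\alpha$, and we condition on it.
The new value is at least the old one, so it suffices to bound costs in terms of the new value.

Next, consider one block in step 3.
Here $4N\le\lambda_0\le16N$ and $\alpha^{-9}\le N^{9/10}$, so \eqref{range} holds if $C_4$ is large.
Put $B=N^2$.
By Theorem \ref{thm:gibbs}, the density $g$ of the block satisfies $g\le e^{16N}+\alpha^{-N}\le e^B$.
Its total variation distance from $P^N$ is at most $2N^{-4}+\Pr\{\text{Poisson}(2N)<N\}\le1/B$.
Under the law of the block, it follows that $\Pr(g>2)\le2/B$ and
\[
\bbE\,g^{1/B}\le2^{1/B}+2e/B\le e^{7/B}.
\]
By Markov's inequality, the product of the $b$ block densities exceeds $e^{8b}$ with probability at most $e^{-b/B}\le1/2$.
Conditioning on the complement changes the law by at most $e^{-b/B}$, and it yields a density $f$ with $\|f\|^2\le2e^{8b}$.

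Since $J\gamma\ge40b$, we have $\Pr\{\Bin(J,\gamma)<b\}\le\exp\{b-40(1-e^{-1})b\}\le e^{-24b}$.
With an exact and unlimited reserve, Theorem \ref{thm:cascade} bounds the $\chi^2$-divergence of the output by $2e^{-16b}$, and hence the total variation distance by $e^{-8b}$.
The number of reserve points used is binomial with mean at most $41bN/(c_1K)\le bN/4$.
It exceeds $bN/2$ with probability at most $e^{-bN/12}$.

Thus an exact reserve of size $bN/2$ gives an output within $3e^{-b/B}$ of $P^{bN}$.
An inexact reserve adds its own total variation error.
Summing over the doublings, the error from steps 2--4 is at most $\delta/10+3\sum_{j\ge0}(\delta/30)^{2^j}\le3\delta/10$.

It remains to count observations.
A run of Algorithm 1 uses a number that is stochastically dominated by a Poisson variable with mean $5LTm$.
For one block, this mean plus $N$ is at most $C\alpha^{-4}\log^4(e/\alpha)N$.
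The cascade uses at most $J\le CbN\alpha^{-4}$ observations.
The sum of $bN$ over all doublings is at most $4n$ plus its initial value.
That initial value and the costs of the two direct runs are polynomial in $1/\alpha$ and $\log(e/\delta)$.

The total is therefore dominated by a constant plus a Poisson variable, with combined mean at most $M/2$ if $C$ is large in \eqref{budget}.
It exceeds $M$ with probability at most $e^{-cM}\le\delta/5$.
All errors add up to less than $\delta$.
Finally, at most $M$ points are ever present, and there are $M^{O(1)}$ rounds and block visits.
Rotating $k$ points takes $O(k^3+k^2p)$ operations, which gives the computational bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $P_0=N_p(0,I_p)$, and let $P_1$ be the same law except that the first variance is $(1+\eta)^{-1}$, where $\eta=Cn^{-1/2}\le1$.
The set $S=\{|x_1|\le3\alpha\}$ has probability at least $\alpha$ under both.
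The Hellinger affinity of $P_0$ and $P_1$ is $\{2\sqrt{1+\eta}/(2+\eta)\}^{1/2}\le e^{-c\eta^2}$.
Hence $P_0^n$ and $P_1^n$ are at total variation distance at least $0.9$ when $C$ is large, and the two output laws are at distance at least $0.7$.

On $S$, the log-likelihood ratio of the two truncated laws ranges over an interval of length $9\eta\alpha^2/2$.
By Hoeffding's lemma, their Kullback--Leibler divergence is at most $3\eta^2\alpha^4$.
Data processing and Pinsker's inequality give $0.7^2\le3M\eta^2\alpha^4/2$, as required.
\end{proof}

The first lemma uses anti-concentration of polynomials, as do \citet{dgtz}.

\begin{lemma}\label{lem:quad}
For $g\in\calQ$, we have $\int_Sg^2\,dP\ge c\alpha^5\|g\|^2$.
If $e^g\in L^2(P)$, then also
\[
\int_S(e^g-1)^2\,dP\ge c\alpha^5\min\{1,\|e^g-1\|^2\}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:quad}]
Let $\sigma=\|g\|>0$.
Theorem 8 of \citet{carbery} gives $P(|g|\le t\sigma)\le C\sqrt t$ for all $t>0$.
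Hence $|g|\ge c\alpha^2\sigma$ on a subset of $S$ of probability at least $\alpha/2$, which proves the first claim.
Since $|e^g-1|\ge\min(|g|,1)/2$, the second integral is at least $c\alpha^5\min(1,\sigma^2)$.
This suffices if $\sigma>1/(4e)$.
Otherwise, Gaussian hypercontractivity gives $\|g^k\|\le(2k\sigma)^k$, so $\|e^g-1\|\le\sum_{k\ge1}(2e\sigma)^k\le4e\sigma$.
\end{proof}

The next computation is of the kind used for the Kac model by \citet{carlen}.

\begin{lemma}\label{lem:three}
For $u\in L^2(P)$, we have $\|(I-R)\{u(z_1)+u(z_2)+u(z_3)\}\|^2\ge\frac23\|u^\perp\|^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:three}]
Let $u_k$ be the Hermite component of degree $k$, and let $U_k=\sum_iu_k(z_i)$.
The operator $R$ preserves Hermite degree, so the degrees may be treated separately.
For $k\ge3$, we have $\|U_k\|^2=3\|u_k\|^2$, and Mehler's formula gives $\|RU_k\|^2=\langle U_k,RU_k\rangle=9\,\bbE(O_{11}^k)\|u_k\|^2$.
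Every entry of a Haar matrix in $\bbG_3$ is distributed as $(1+2\cos t)/3$ with $t$ uniform.
Thus $\bbE O_{11}^3=7/27$, and $\bbE O_{11}^k\le\bbE O_{11}^4=19/81<7/27$ for $k\ge4$.
It follows that $\|(I-R)U_k\|^2\ge\frac23\|u_k\|^2$.
\end{proof}

The following lemma is a stability version of the Kac--Bernstein characterization.
Invariance of three copies was used to test Gaussian quantum states by \citet{girardi}, and dimension-free guarantees for such tests were obtained by \citet{iyer}, \citet{briet} and \citet{rad}.
We give a short proof of the form that we need.

\begin{lemma}\label{lem:fit}
Let $\psi\ge0$ and $\|\psi\|=1$, and put $\beta=\int\psi\,dP$ and $\eta=\|(I-R)\psi^{\otimes3}\|$.
If $\eta<\beta^3/20$, then $\|\psi-e^g\|\le3\eta$ for some $g\in\calQ$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:fit}]
For a nondegenerate Gaussian $Q$, let $\chi=(dQ/dP)^{1/2}$.
The affinity $\int\chi\,dP$ tends to zero as the parameters of $Q$ leave compact sets.
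So does $\langle\psi,\chi\rangle$, because it is at most $s\int\chi\,dP+\|\psi1\{\psi>s\}\|$ for every $s$.
Choose $Q$ to maximize $t=\langle\psi,\chi\rangle$, so that $t\ge\beta$.

Write $\psi/\chi=t+u$, where $u$ has mean zero under $Q$.
The scores of the Gaussian family span the centered quadratics, so the first-order conditions say that $u$ is orthogonal to $\calQ$ in $L^2(Q)$.
Since $\chi^{\otimes3}$ is invariant, $\|(I-R)(t+u)^{\otimes3}\|=\eta$ in $L^2(Q^3)$.
All remaining norms are under $Q$, for which Lemma \ref{lem:three} also holds.

For $\rho\in[0,1]$, obtain $u_\rho$ by multiplying the Hermite component of $u$ of degree $k$ by $\rho^k$.
The corresponding operator on $L^2(Q^3)$ is a contraction that commutes with $R$.
Hence $\|(I-R)(t+u_\rho)^{\otimes3}\|\le\eta$.
With $v=\|u_\rho\|$, we have
\[
(t+u_\rho)^{\otimes3}=t^3+t^2\sum_{i=1}^3u_\rho(z_i)+W,\qquad\|W\|^2=3t^2v^4+v^6.
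\]
If $v\le t/10$, then $\|W\|\le t^2v/5$, and Lemma \ref{lem:three} gives $(\sqrt{2/3}-1/5)t^2v\le\eta$.
Thus $v\le2\eta/t^2<t/10$.
As $v$ is continuous in $\rho$ and vanishes at $\rho=0$, this bound holds at $\rho=1$.
Finally, $1=t^2+\|u\|^2\le1.01t^2$, so $\|u\|\le3\eta$.
Take $e^g=t\chi$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\xi$ be an invariant random cloud with a density with respect to $\Pi_1$.
Let $r\ge0$ satisfy $\|r\|_1\le\Lambda$, where $\Lambda\ge1$, and put $\calK=\KL\{{\rm law}(\xi)\,\|\,\Poi(rP)\}$.
Then
\[
V(r)\le C\alpha^{-5}\int_S\varphi(r)\,dP+C\Lambda^3\alpha^{-9}\calK.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:local}]
Let $I_S=\int_S(\sqrt r-1)^2dP$, which is at most $\int_S\varphi(r)\,dP$ by \eqref{phi}.
The claim is immediate if $I_S\ge\alpha/4$.
Otherwise, the Cauchy--Schwarz inequality gives $\int_S\sqrt r\,dP\ge a/2$ and $\|r\|_1\ge a/4$.
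Hence $\psi=(r/\|r\|_1)^{1/2}$ satisfies $\beta=\int\psi\,dP\ge\alpha/(2\sqrt\Lambda)$.

Thin both clouds, keeping each point with probability $\min(1,1/\|r\|_1)$.
The thinned Poisson process has total mass $w\in[\alpha/4,1]$.
On clouds of three points, it has density $e^{-w}w^3(\psi^2)^{\otimes3}/6$ with respect to $P^3$, while the thinned $\xi$ has an invariant density.
The squared $L^2$ distance between root densities is at most the Kullback--Leibler divergence, which thinning does not increase.
Therefore $\eta=\|(I-R)\psi^{\otimes3}\|$ satisfies $\eta^2\le C\alpha^{-3}\calK$.

If $\eta\ge\beta^3/20$, then $\calK\ge c\alpha^9\Lambda^{-3}$ and the claim holds.
Otherwise, Lemma \ref{lem:fit} gives $g\in\calQ$ with $\|\sqrt r-e^g\|^2\le9\Lambda\eta^2$.
By Lemma \ref{lem:quad},
\[
V(r)\le2\min\{1,\|e^g-1\|^2\}+18\Lambda\eta^2\le C\alpha^{-5}(I_S+\Lambda\eta^2),
\]
which proves the claim.
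\end{proof}

\begin{lemma}\label{lem:tail}
Let $k\ge j\ge3$ be integers, and let $G$ be an invariant function of $j$ points with $0\le G\le e^k$ and $\int G\,dP^j\le1$.
For every Borel set $A$ and $t\ge1$,
\[
\int G\,1_A(z_1)\,dP^j\le e^{1-t}+eP(A)^{cj/(kt)}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
Let $Z=R\{1_A(z_1)\}$.
By invariance and H\"older's inequality, the integral equals $\int GZ\,dP^j\le e(\int Z^kdP^j)^{1/k}$.
Let $o_1,\ldots,o_k$ be the first rows of independent Haar matrices, and let $\Gamma$ be their Gram matrix.
Then $\int Z^kdP^j=\Pr(Y_1,\ldots,Y_k\in A)$, where $Y_l=\sum_io_{li}z_i$.
Given the rows, the $Y_l$ are standard Gaussian vectors with joint covariance $\Gamma\otimes I_p$.

Theorem 1(i) of \citet{cdp} states that if jointly Gaussian standard vectors have joint covariance at most $xI$, then $\bbE\prod_lh_l(Y_l)\le\prod_l\{\bbE h_l(Y_l)^x\}^{1/x}$ for nonnegative $h_l$.
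Thus the conditional probability is at most $P(A)^{k/x}$ whenever $\|\Gamma\|_{\rm op}\le x$.

Each $o_l$ is $j^{-1}(1,\ldots,1)$ plus a uniform point on a sphere of radius less than one in a subspace of dimension $j-1$.
Hence $\bbE\exp(c_0j\langle o_l,v\rangle^2)\le2$ for all unit vectors $v$ and a universal $c_0>0$.
Since $\|\Gamma\|_{\rm op}=\sup_v\sum_l\langle o_l,v\rangle^2$, a $1/4$-net of the unit sphere gives
\[
\Pr(\|\Gamma\|_{\rm op}>x)\le9^j2^ke^{-c_0jx/2}\le e^{-kt}\qquad\text{for }x=8kt/(c_0j).
\]
Therefore $(\int Z^kdP^j)^{1/k}\le e^{-t}+P(A)^{1/x}$.
\end{proof}

The next lemma is the main estimate for Algorithm 1.
Its proof uses the entropy formula behind the modified log-Sobolev inequality of \citet{wu}.
It also uses the principle that conditioning makes the remaining variables nearly independent \citep{rt}.

\begin{lemma}\label{lem:entropy}
Suppose \eqref{range} holds with $C_2$ large, and $\lambda_0/2\le\lambda\le\lambda_0$.
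Let $f$ be an invariant density with respect to $\Pi_\lambda$, with values in $[e^{-\lambda_0},e^{\lambda_0}]$.
Then
\[
\Ent(f_{(1-\theta)\lambda})\le C\alpha^{-5}L^3\{\Ent(f)-\Ent(\bar f)\}+\tfrac14\Ent(f)+e^{-3L}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:entropy}]
Give the points independent uniform labels in $[0,\lambda]$, and let $\omega_u$ be the cloud of points with label at most $u$.
Unless indicated otherwise, probabilities refer to the law $f\,d\Pi_\lambda$.
Put
\[
u_1=(1-\theta)\lambda,\qquad H(u)=\Ent(f_u),\qquad r_u(x)=\frac{f_u(\omega_u+x)}{f_u(\omega_u)},\qquad h(u)=\bbE D(r_u).
\]

\emph{Step 1: entropy identities.}
For bounded $G$, the derivative of $\int G\,d\Pi_u$ in $u$ is $\iint\{G(\omega+x)-G(\omega)\}\,dP(x)\,d\Pi_u(\omega)$.
Similarly, $\partial_uf_u(\omega)=-\int\{f_u(\omega+x)-f_u(\omega)\}\,dP(x)$.
With $\Psi(s,t)=s\varphi(t/s)$, the chain rule gives
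\[
H'(u)=\iint\Psi\{f_u(\omega),f_u(\omega+x)\}\,dP(x)\,d\Pi_u(\omega)=h(u),\qquad H(0)=0.
\]
The function $\Psi$ is jointly convex, and $f_u(\omega_u)$ and $f_u(\omega_u+x)$ are martingales under $\Pi_\lambda$.
Hence $h$ is nondecreasing.

Apply the same identity to $\bar f$.
The integrand vanishes for $x\in S$.
For $x\notin S$, the two arguments of $\Psi$ are replaced by their conditional expectations given $\omega_u\cap S^c$.
By Jensen's inequality,
\begin{equation}\label{inside}
\Ent(f)-\Ent(\bar f)\ge\int_0^\lambda\bbE\int_S\varphi(r_u)\,dP\,du.
\end{equation}

\emph{Step 2: a bound for $\calV=\int_0^{u_1}\bbE V(r_u)\,du$.}
Fix $u\le u_1$ and $0<s\le\lambda-u$, and let $\xi$ be the cloud of points with labels in $(u,u+s]$.
Given $\omega_u$, it has the invariant density $f_{u+s}(\omega_u+\xi)/f_u(\omega_u)\le e^{2\lambda_0}$ with respect to $\Pi_s$.
Its mean measure is $sr_uP$, by the Mecke equation \citep[Theorem 4.1]{last}.
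The log-density of $\Poi(sr_uP)$ with respect to $\Pi_s$ is $\sum_{x\in\xi}\log r_u(x)-s(\|r_u\|_1-1)$.
So the conditional law $\nu_\xi$ of $\xi$ satisfies
\begin{equation}\label{pyth}
\KL(\nu_\xi\,\|\,\Pi_s)=\KL\{\nu_\xi\,\|\,\Poi(sr_uP)\}+sD(r_u).
\end{equation}
Taking $s=\lambda-u\ge\theta\lambda$ gives $sD(r_u)\le2\lambda_0$, and therefore
\begin{equation}\label{apriori}
D(r_u)\le40L,\qquad(\lambda-u)\|r_u\|_1\le4\lambda_0,\qquad\|r_u\|_1\le80L.
\end{equation}

Now take $s=1$, and let $\calK_u$ be the first term on the right of \eqref{pyth}.
Then $\bbE\calK_u=H(u+1)-H(u)-h(u)\le h(u+1)-h(u)$.
By monotonicity of $h$,
\[
\int_0^{u_1}\bbE\calK_u\,du\le h(u_1+1)\le\frac{H(\lambda)}{\theta\lambda-1}\le\frac{20L}{\lambda}\Ent(f).
\]
Lemma \ref{lem:local} with $\Lambda=80L$, together with \eqref{inside}, yields
\begin{equation}\label{Vbound}
\calV\le C\alpha^{-5}\{\Ent(f)-\Ent(\bar f)\}+CL^4\alpha^{-9}\lambda^{-1}\Ent(f).
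\end{equation}

\emph{Step 3: comparison of $D$ with $V$.}
Fix $u\le u_1$, take $s=\lambda-u$, condition on $\omega_u$, and write $r=r_u$.
Let $A=\{x:\log r(x)>C'L^3\}$ for a large universal constant $C'$.
Using \eqref{apriori} when $V(r)=1$ and \eqref{phi} otherwise, we have
\[
D(r)\le CL^3V(r)+\int_Ar\log r\,dP.
\]
Let $W=\sum_{x\in\xi}\log\{1+r(x)\}$.
Under $\Pi_s$, the mean of $e^W$ is $e^{s\|r\|_1}\le e^{4\lambda_0}$, so under $\nu_\xi$ it is at most $e^{6\lambda_0}$.
Thus $(W-7\lambda_0)_+$ has mean at most $e^{-\lambda_0}$, and
\[
s\int_Ar\log r\,dP\le7\lambda_0\,\nu_\xi(\xi\cap A\ne\emptyset)+e^{-\lambda_0}.
\]
The same exponential moment argument gives $\nu_\xi(|\xi|>5\lambda_0)\le e^{-\lambda_0}$.

For each size $j\in[s/64,5\lambda_0]$, apply Lemma \ref{lem:tail} to the density of $\xi$ on $\{|\xi|=j\}$, with $k=\lceil5\lambda_0\rceil$ and $t=10L$.
Here $j/(kt)\ge c/L^2$, and $P(A)\le80Le^{-C'L^3}$ by \eqref{apriori}.
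If $C'$ is large, we obtain $\nu_\xi(|\xi|=j,\ \xi\cap A\ne\emptyset)\le Cje^{-10L}$.
Summing over $j$ and using $\lambda_0\le e^L$ and $\lambda_0/s\le20L$,
\[
\int_Ar\log r\,dP\le CL\{\nu_\xi(|\xi|<s/64)+e^{-8L}\}.
\]
Let $\pi_0=\Pr(|\omega_\lambda|<\lambda/32)$.
Given $|\omega_\lambda|$, the size of $\xi$ is binomial with success probability $s/\lambda$.
A Chernoff bound gives $\Pr(|\xi|<s/64)\le\pi_0+e^{-s/256}\le\pi_0+e^{-8L}$.
Averaging over $\omega_u$ and integrating over $u$,
\begin{equation}\label{Hbound}
H(u_1)\le CL^3\calV+CL\lambda(\pi_0+e^{-8L}).
\end{equation}

\emph{Step 4: small clouds.}
For $v\in[\lambda/4,\lambda/2]$, let $B_v=\{|\omega_v|\le v/8\}$, so that $\Pr(B_v)\ge\pi_0$.
Given $|\omega_\lambda|=j>\lambda/4$, a Chernoff bound shows that $B_v$ has probability at most $e^{-j/32}$.
Since $(\lambda-v)\|r_v\|_1=\bbE(|\omega_\lambda|-|\omega_v|\mid\omega_v)$, we have
\[
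\bbE(\|r_v\|_11_{B_v})\le\frac2\lambda\bbE(|\omega_\lambda|1_{B_v})\le\frac12\Pr(B_v)+e^{-8L}.
\]
Markov's inequality gives $\Pr(\|r_v\|_1\le3/4)\ge\pi_0/3-2e^{-8L}$.
On this event, $V(r_v)\ge(1-\sqrt{3/4})^2$.
Integrating over $v$ shows that $\lambda\pi_0\le C\calV+C\lambda e^{-8L}$.

By \eqref{range}, $L$ is large when $C_2$ is large, so \eqref{Hbound} becomes $H(u_1)\le CL^3\calV+e^{-3L}$.
Insert \eqref{Vbound}, and note that $CL^7\alpha^{-9}/\lambda\le1/4$ by \eqref{range}.
This completes the proof.
\end{proof}

For the last lemma, let $\bbE_j$ denote integration of $z_j$ under $P$, and let $\Delta_j=I-\bbE_j$.
Let $E=\{z_1\in S,\ z_2,\ldots,z_q\notin S\}$.
For $F\in L^2(P^N)$, define
\[
\calE_P(F)=\|\Delta_1F\|^2,\qquad\calE_S(F)=q\inf_h\int1_E(F-h)^2\,dP^N,
\]
where $h$ ranges over the functions that do not depend on $z_1$.

\begin{lemma}\label{lem:gap}
There are universal constants $c_1\le1$ and $C_3$ such that the following holds.
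If $\alpha\le a\le4\alpha$, $K\ge2$, and $N\ge C_3K^2\alpha^{-6}$ is a multiple of $K$, then every invariant $F\in L^2(P^N)$ satisfies
\[
\calE_S(F)+\frac{\alpha^4}{K}\calE_P(F)\ge\frac{2c_1\alpha^4}{N}\Var(F).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:gap}]
Let $w_k$ be the total squared norm of the terms of order $k$ in the Hoeffding decomposition of $F$.
By symmetry,
\begin{equation}\label{high}
\calE_P(F)=\sum_k\frac kNw_k\ge\frac KN\sum_{k>K}w_k.
\end{equation}
Let $N'=N-N/K$ and $F'=\bbE(F\mid z_1,\ldots,z_{N'})$.
This function is invariant, and its terms of order $k$ have total squared norm $\rho_kw_k$, where $\rho_k=\binom{N'}k/\binom Nk\le e^{-k/K}$.
For $k\le K$, we have $\rho_k\ge\{1-3/(2K)\}^K\ge1/16$.
Therefore
\begin{align}
A_1&:=\|\Delta_1F'\|^2=\sum_k\frac k{N'}\rho_kw_k\ge\frac1{16N}\sum_{1\le k\le K}w_k,\label{A1}\\
A_2&:=\|\Delta_1\Delta_2F'\|^2\le\sum_k\Big(\frac k{N'}\Big)^2\rho_kw_k\le\frac{4K^2}{N^2}\Var(F).\label{A2}
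\end{align}

Let $u=\bbE_2\cdots\bbE_{q+2}\Delta_1F'$, a function of $z_1$ and $y=(z_{q+3},\ldots,z_{N'})$.
The Efron--Stein inequality gives $\|\Delta_1F'-u\|^2\le(q+1)A_2$.
Averaging $F'$ over $z_4,\ldots,z_{q+2}$ leaves a function that is invariant in $(z_1,z_2,z_3)$.
Its Hoeffding decomposition in these three variables has the form
\[
u_0(y)+\sum_{i=1}^3u(z_i,y)+W,\qquad\|W\|^2\le3A_2.
\]
Applying $I-R$ and Lemma \ref{lem:three} for each $y$ gives $\|u^\perp\|^2\le5A_2$, where the projection acts on $z_1$.
Now $g=u-u^\perp$ is an orthogonal projection of $\Delta_1F'$, so
\[
A_1-\|g\|^2=\|\Delta_1F'-g\|^2\le7qA_2.
\]

The event $E$ involves only the first $q$ points.
By Jensen's inequality, replacing $F$ by $F'$ does not increase $\calE_S$, and we may then subtract $\bbE_1F'$ without changing it.
Hence
\[
\calE_S(F)/q\ge\frac12\inf_h\int1_E(g-h)^2\,dP^N-\|\Delta_1F'-g\|^2.
\]
As a function of $z_1$, $g-h$ lies in $\calQ$, and $g$ has mean zero.
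Moreover, $g$ does not depend on $z_2,\ldots,z_q$, and these points all lie outside $S$ with probability at least $1-(q-1)a\ge1/2$.
By Lemma \ref{lem:quad}, the infimum is at least $c\alpha^5\|g\|^2$.
Using $1/(8\alpha)\le q\le2/\alpha$, \eqref{A1} and \eqref{A2}, we obtain
\[
\calE_S(F)\ge cq\alpha^5A_1-Cq^2A_2\ge\frac{c\alpha^4}{N}\sum_{1\le k\le K}w_k-\frac{CK^2}{\alpha^2N^2}\Var(F).
\]
Adding $\alpha^4/K$ times \eqref{high} and taking $C_3$ large completes the proof.
\end{proof}

\end{document}
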